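\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
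\newcommand{\bS}{\mathbf{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title[Commuting subalgebras and products of two rank one groups]{Commuting non-amenable subalgebras for lattices in a product of two rank one groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a discrete subgroup of a product of two rank one simple groups over local fields of characteristic zero. We show that exactly one of two things happens: $\Gamma$ contains $\FF_2 \times \FF_2$, or every subalgebra of $\cL(\Gamma)$ without amenable direct summand has an amenable relative commutant. In particular $\cL(\FF_2 \times \FF_2)$ embeds neither into $\cL(\PSL_2(\ZZ[1/\ell]))$, with $\ell$ prime, nor into $\cL(\PSL_2(\ZZ[\sqrt{2}]))$, although these groups are all measure equivalent. Every full subfactor of the latter two factors is prime.
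\end{abstract}

Ozawa \cite{Oz04} discovered that the von Neumann algebra of a hyperbolic group is \emph{solid}: each diffuse subalgebra has an amenable relative commutant. Strong solidity, where the normalizer takes the place of the relative commutant, was later obtained for free groups \cite{OP10} and for hyperbolic groups \cite{CS13, PV14}. A subgroup $\ZZ \times \FF_2$ rules out both properties, and one would like to know when commutation in $\cL(\Gamma)$ always comes from commutation in $\Gamma$. Borst and Caspers \cite{BC24} proved that this subgroup is the only obstruction to strong solidity among right-angled Coxeter groups. Blufstein, Goldman and Oyakawa \cite{BGO25} extended this to all Coxeter groups and to virtually cocompact special groups. They showed that in these classes a group without $\ZZ \times \FF_2$ is biexact, so that the methods for hyperbolic groups apply.

Irreducible lattices are the basic examples where that explanation fails. By a \emph{rank one group} we mean a group $\bG(k)$, where $k$ is a local field of characteristic zero and $\bG$ is a connected almost $k$-simple $k$-group of $k$-rank one. Let $\ell$ be a prime and let $\mathcal{O}$ be the ring of integers of a real quadratic field. Then
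\[
\PSL_2(\ZZ[1/\ell]) < \PGL_2(\RR) \times \PGL_2(\QQ_\ell), \qquad \PSL_2(\mathcal{O}) < \PGL_2(\RR) \times \PGL_2(\RR)
\]
are lattices in products of two rank one groups. They do not contain $\ZZ \times \FF_2$. However, they are measure equivalent to $\FF_2 \times \FF_2$ and therefore not biexact \cite{Sa09}.

Ioana \cite[Section 6]{Io18} posed the problem of proving strong solidity for irreducible lattices in products of rank one groups. Popa and Vaes \cite{PV14} showed that their factors have no Cartan subalgebra, and Drimbe, Hoff and Ioana \cite{DHI19} showed that they are prime. Both theorems concern regular subalgebras. As far as we know, it has remained open whether these factors contain $\cL(\FF_2 \times \FF_2)$. The recent solid factors of non-biexact groups in \cite{Wa26} come from wreath products and are of a different nature.\footnote{The preprint \cite{Ra11} announces the Akemann--Ostrand property, which implies solidity, for $\PGL_2(\ZZ[1/\ell])$ and $\mathrm{SL}_3(\ZZ)$. The later paper \cite{BR21} lists the case of $\mathrm{SL}_3(\ZZ)$ as open, and \cite{BGO25} records as open whether any non-biexact group has a solid von Neumann algebra. We make no use of \cite{Ra11}.}

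\vspace{0.3cm}

Our main result decides, for every discrete subgroup of a product of two rank one groups, whether its von Neumann algebra contains commuting non-amenable subalgebras.

\begin{theoremx}\label{Thm=A}
Let $G_1, G_2$ be rank one groups and let $\Gamma < G_1 \times G_2$ be a discrete subgroup. Exactly one of the following holds:
\begin{enumerate}
\item $\Gamma$ contains $\FF_2 \times \FF_2$.
\item For every von Neumann subalgebra $Q \subseteq p\cL(\Gamma)p$ without amenable direct summand, $Q' \cap p\cL(\Gamma)p$ is amenable.
\end{enumerate}
\end{theoremx}

\begin{corollaryx}\label{Cor=B}
Let $\Gamma$ be $\PSL_2(\ZZ[1/\ell])$ or $\PSL_2(\mathcal{O})$. No amplification of $\cL(\Gamma)$ contains a tensor product of two non-amenable $\mathrm{II}_1$ factors, and in particular none contains $\cL(\FF_2 \times \FF_2)$. Every full $\mathrm{II}_1$ subfactor of $\cL(\Gamma)$ is prime.
\end{corollaryx}

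So the second alternative of Theorem \ref{Thm=A} is not invariant under measure equivalence, and it cannot be derived from biexactness of $G_1$ and $G_2$ alone.

Solidity is the stronger assertion that the relative commutant in Theorem \ref{Thm=A} is atomic. We prove this for subalgebras that are \emph{bounded} along one of the factors $G_i$, see Definition \ref{Dfn=Bounded}. Examples are the subalgebras of $\cL(\Lambda)$, where $\Lambda < \Gamma$ has a relatively compact projection to $G_i$.

\begin{theoremx}\label{Thm=C}
Let $\Gamma$ be as in Theorem \ref{Thm=A} and suppose that it does not contain $\ZZ \times \FF_2$. If $Q \subseteq p\cL(\Gamma)p$ has no amenable direct summand and is bounded along $G_1$ or along $G_2$, then $Q' \cap p\cL(\Gamma)p$ is atomic.

Moreover, every von Neumann subalgebra of $\cL(\PGL_2(\ZZ))$ without amenable direct summand has an atomic relative commutant in $\cL(\PGL_2(\QQ))$.
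\end{theoremx}

These results fall short of a full solution of Ioana's problem. We do not prove solidity or strong solidity, and Theorem \ref{Thm=A} is limited to two factors, whereas \cite{DHI19} allows any number. Remark \ref{Rmk=Open} describes the case that is left.

The proofs rest on a structure theorem, Theorem \ref{Thm=Structure}, which places a commuting pair inside the commutants of projective representations of closed subgroups $H_1 < G_1$ and $H_2 < G_2$. The idea is to form the commutant of $Q$ in $L^\infty(G_2) \rtimes \Gamma$, where the whole group $G_2$ acts by right translations. Non-amenability of $Q$ and discreteness of $\Gamma$ produce an irreducible representation of a part of this commutant that contains compact operators. Its stabilizer is $H_2$. A second averaging argument produces $H_1$. In a rank one group, a closed subgroup whose representations generate non-amenable algebras is discrete modulo a compact subgroup, and this yields commuting subgroups of $\Gamma$.

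Several ingredients are borrowed. Lemma \ref{Lem=AO} is Ozawa's argument \cite{Oz04}, with the isometry used in \cite{CS13, BDV18}. Boundedness is a form of the $\Phi$-embeddings of Brothier, Deprez and Vaes \cite{BDV18}. Lemma \ref{Lem=Mackey} is an instance of Mackey's analysis \cite{Ma58}. Elements that are continuous for one factor of a product group also play a central role in \cite{BBHP22}, and Lemma \ref{Lem=Growth} is inspired by Bernstein \cite{Be74}. Sections \ref{Sect=Bounded} and \ref{Sect=Locate} prove the structure theorem, Section \ref{Sect=Closed} treats closed subgroups, and Section \ref{Sect=Main} combines the two. The short proof of Theorem \ref{Thm=MainImplication} shows how the pieces fit and can be read first.

\section{Preliminaries}\label{Sect=Preliminaries}

Throughout, $G_1$ and $G_2$ are unimodular, locally compact, second countable groups, and $\Gamma < G_1 \times G_2$ is a discrete subgroup that is exact. We write $\pi_i: \Gamma \to G_i$ for the projections and $1$ for the identity of any group.

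\subsection{Von Neumann algebras, intertwining-by-bimodules}
Let $M = \cL(\Gamma)$ be generated by the left regular representation $\lambda$ on $\ell^2(\Gamma)$, with trace $\tau$. Put $\rho_\gamma \delta_x = \delta_{x\gamma^{-1}}$, so that $M = \rho(\Gamma)'$. The notation $Q \subseteq pMp$ means that $Q$ is a von Neumann subalgebra with unit $p \neq 0$. Amenable means injective. This property passes to commutants, to weak closures of directed unions and to subalgebras of finite von Neumann algebras. If $r \neq 0$ is a projection commuting with $Q$, then $Qr$ is isomorphic to a direct summand of $Q$.

For a subgroup $\Lambda < \Gamma$, the Jones extension of $\cL(\Lambda) \subseteq M$ is $\rho(\Lambda)'$. For positive $T \in \rho(\Lambda)'$ put
\[
\Theta_\Lambda(T) = \sum_{\gamma \in \Gamma/\Lambda} \rho_\gamma T \rho_\gamma^*.
\]
If this sum is bounded it belongs to $M$, and $\tau(\Theta_\Lambda(T))$ is the canonical trace of $T$. By Popa's theorem \cite[Theorem 2.1]{Po06}, we have $Q \prec_M \cL(\Lambda)$ if and only if $Q' \cap p\rho(\Lambda)'p$ contains a non-zero positive element of finite trace. In that case $\Lambda$ is infinite if $Q$ is diffuse, and $\Lambda$ is non-amenable if $Q$ has no amenable direct summand.

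\begin{definition}
A non-zero projection $z \in \rho(\Lambda)'$ is \emph{$\Lambda$-wandering} if $\rho_\gamma z \rho_\gamma^*$ is orthogonal to $z$ for all $\gamma \in \Gamma \setminus \Lambda$.
\end{definition}

For such $z$ the map $\Theta_\Lambda$ extends to an injective normal $*$-homomorphism $z\rho(\Lambda)'z \to M$. Hence $z\rho(\Lambda)'z$ is a finite von Neumann algebra.

\subsection{Crossed products as fields of operators}
Let $\Gamma$ act on a standard $\sigma$-finite measure space $Y$, preserving the measure. By the commutation theorem, $N_Y = L^\infty(Y) \rtimes \Gamma$ is the algebra of essentially bounded measurable fields
\[
T: Y \to B(\ell^2(\Gamma)) \quad \text{with} \quad T(\gamma y) = \rho_\gamma T(y) \rho_\gamma^*.
\]
Here $M$ consists of the constant fields, and $f \in L^\infty(Y)$ acts by $\delta_x \mapsto f(xy)\delta_x$ in the fibre over $y$. The trace is $\Tr(T) = \int_Y \langle T(y)\delta_1, \delta_1\rangle \, dy$. The Fourier expansion $T = \sum_\gamma T_\gamma \lambda_\gamma$ identifies $L^2(N_Y)$ with $L^2(Y) \otimes \ell^2(\Gamma)$, and
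\[
\lambda_a (\zeta \otimes \delta_\gamma) \lambda_b = a\zeta \otimes \delta_{a\gamma b}, \qquad \|T_\gamma\|_2^2 = \int_Y |\langle T(y)\delta_1, \delta_\gamma\rangle|^2 \, dy .
\]
When $Y$ is a point we recover $M$.

For a compact set $C \subseteq G_i$, let $\Pi_C$ be the projection onto $L^2(Y) \otimes \ell^2(\pi_i^{-1}(C))$. A sequence $(\xi_n)$ in $L^2(N_Y)$ \emph{escapes along $G_i$} if $\|\Pi_C \xi_n\|_2 \to 0$ for all such $C$. A set of vectors $\xi$ is \emph{subtracial} if there is one constant $c$ with $\|x\xi\|_2 \leq c\|x\|_2$ and $\|\xi x\|_2 \leq c\|x\|_2$ for all $x \in M$.

Let $T \in N_Y \cap L^2(N_Y)$ and $\varphi \in C_c(G_i)^+$. Inside $N_{G_i \times Y}$ we have
\begin{equation}\label{Eqn=Coefficient}
\Tr(T\varphi T^* \varphi) = \sum_{\gamma \in \Gamma} \|T_\gamma\|_2^2 \int_{G_i} \varphi(\pi_i(\gamma)^{-1}g)\varphi(g) \, dg .
\end{equation}
For every compact $C \subseteq G_i$ we can choose $\varphi$ such that the integral is at least $1$ whenever $\pi_i(\gamma) \in C$. We call such a $\varphi$ \emph{adapted to $C$}. The left side of \eqref{Eqn=Coefficient} is then at least $\|\Pi_C T\|_2^2$.

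Put $N_i = N_{G_i}$, where $\Gamma$ acts on $G_i$ by left translations. The formula $\alpha_g(T)(h) = T(hg)$ defines a trace preserving action of $G_i$ on $N_i$ that fixes $M$ pointwise. Let $N_i^c$ be the C$^*$-algebra of those $T$ for which $g \mapsto \alpha_g(T)$ is norm continuous. Such a $T$ is a norm limit of its convolutions with functions in $C_c(G_i)$. It is therefore represented by a unique norm continuous field, and $T(g)$ makes sense for every $g$.

\subsection{Locally compact groups}
Following \cite{BDV18}, a locally compact group $G$ has \emph{property (S)} if there is a continuous map $\eta$ from $G$ to the positive unit vectors of $L^2(G)$ such that
\begin{equation}\label{Eqn=S}
\lim_{k \to \infty} \|\eta(gkh) - g \cdot \eta(k)\|_2 = 0,
\end{equation}
uniformly for $g,h$ in compact sets. (We have taken square roots of the densities used there.) Hyperbolic locally compact groups have property (S) \cite[Examples D]{BDV18}, so rank one groups do. Countable linear groups are exact \cite{GHW05}. Hence our standing assumptions hold for all discrete subgroups of a product of two rank one groups.

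A \emph{projective representation} $w$ of $H$ on a separable Hilbert space $\cH$ is a point-norm continuous action of $H$ on the compact operators $K(\cH)$. The element $h$ acts as $\Ad w_h$ for a unitary $w_h$ that is unique up to a scalar. We write $w(H)'$ for the commutant of these unitaries. They form a continuous unitary representation of a locally compact, second countable central extension $\widetilde{H}$ of $H$ by the circle.

\section{Bounded subalgebras}\label{Sect=Bounded}

In this section we show that commuting non-amenable subalgebras are bounded along opposite factors. We fix $Q \subseteq pMp$ and put $P = Q' \cap pMp$. For $f \in C_c(G_i)$, let $b_f$ be the orthogonal projection of $pfp$ onto the $Q$-central vectors of $pL^2(N_i)p$.

\begin{lemma}\label{Lem=Average}
The following hold.
\begin{enumerate}
\item\label{Item=Av1} We have $b_f \in Q' \cap pN_i^c p$. The map $f \mapsto b_f$ is linear, positive and contractive for the uniform norms, and $\alpha_g(b_f) = b_{f(\,\cdot\, g)}$.
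\item\label{Item=Av2} If $f \geq 0$ and $H < G_i$ is closed with left Haar measure $dh$, then $\int_H b_f(h) \, dh$ is a bounded operator. In particular there is a $c$ with $\Tr(x^* b_f x) \leq c\|x\|_2^2$ for all $x \in M$.
\item\label{Item=Av3} The projection $s_i(Q) := \bigvee_{f \geq 0} \supp b_f(1)$ lies in the center of $P$, and $s_i(Q)\xi = \xi$ for every $Q$-central $\xi \in pL^2(N_i)p$.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{Item=Av1} The vector $b_f$ is the element of minimal norm in the closed convex hull of $\{ufu^* \mid u \in \cU(Q)\}$. This gives positivity and $\|b_f\| \leq \|f\|_\infty$. Equivariance holds because $\alpha_g$ is a unitary on $L^2(N_i)$ that commutes with the $M$-actions. Uniform continuity of $f$ then gives $b_f \in N_i^c$.

\eqref{Item=Av2} Let $D = \supp f$. For compact $E \subseteq H$ we have $\int_E b_f(h)\,dh = b_F(1)$, where $F(g) = \int_E f(gh)\,dh$. If $gh_0 \in D$ for some $h_0 \in H$, then $\{h \in H \mid gh \in D\} \subseteq h_0(H \cap D^{-1}D)$. So $\|F\|_\infty$ is bounded independently of $E$. The last statement is the case $H = G_i$.

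\eqref{Item=Av3} Put $s = s_i(Q)$. The set of operators $b_f(1)$ is invariant under $\Ad \rho_\gamma$ and commutes with $Q$, so $s \in P$. By \eqref{Item=Av1}, $sb_f = b_f$ for all $f$. Let $\xi$ be $Q$-central and put $\zeta = (p-s)\xi$. The normal functional $\langle \,\cdot\, \zeta, \zeta\rangle$ on $N_i$ is $Q$-central, so $\langle f\zeta, \zeta\rangle = \langle b_f \zeta, \zeta\rangle = 0$. Letting $f$ increase to $1$ gives $\zeta = 0$. Thus $s$ is the smallest projection in $M$ that fixes all $Q$-central vectors from the left. These vectors form a left $P$-module, so $s$ commutes with $P$.
\end{proof}

\begin{definition}\label{Dfn=Bounded}
We say that $Q$ is \emph{bounded along $G_i$} if $s_i(Q) = p$.
\end{definition}

For a projection $r \in P$, the element $b_f$ associated with $Qr$ is $rb_fr$. So $Qr$ is bounded along $G_i$ whenever $0 \neq r \leq s_i(Q)$. If $Q \subseteq \cL(\Lambda)$ and $\pi_i(\Lambda)$ is relatively compact, then $Q$ is bounded along $G_i$. Indeed, there are $\Lambda$-invariant functions $f_n \in C_c(G_i)$ increasing to $1$, and the vectors $pf_n$ are $Q$-central. The next lemma describes boundedness in terms of Fourier coefficients.

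\begin{lemma}\label{Lem=Escape}
Let $r \in P$ be a non-zero projection.
\begin{enumerate}
\item\label{Item=Esc1} Let $J \subseteq \{1,2\}$ and suppose $rs_i(Q) = 0$ for $i \in J$. Then there are $u_n \in \cU(Q)$ such that $(u_nr)$ escapes along $G_i$ for all $i \in J$.
\item\label{Item=Esc2} If $r \leq s_i(Q)$, then no such sequence escapes along $G_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{Item=Esc1} Take compact sets $C_i \subseteq G_i$ and functions $\varphi_i$ adapted to them. Put $\xi = \bigoplus_{i \in J} r\varphi_i r$. By Lemma \ref{Lem=Average} \eqref{Item=Av3}, the space $\bigoplus_{i \in J} rL^2(N_i)r$ has no non-zero $Q$-central vector. So $0$ lies in the closed convex hull of the vectors $u\xi u^*$, $u \in \cU(Q)$. By \eqref{Eqn=Coefficient},
\[
\langle u\xi u^*, \xi\rangle \geq \sum_{i \in J} \|\Pi_{C_i}(ur)\|_2^2 .
\]
Hence the right side can be made arbitrarily small. Now let the $C_i$ exhaust $G_i$.

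\eqref{Item=Esc2} Let $\zeta, \zeta' \in C_c(G_i)$ and $a,b \in \Gamma$. By the Cauchy--Schwarz inequality there is a compact $C \subseteq G_i$ such that
\[
|\langle v(\zeta \otimes \delta_a)v^*, \zeta' \otimes \delta_b\rangle| \leq \|\zeta\|_2 \|\zeta'\|_2 \|\Pi_C v\|_2
\]
for all contractions $v \in M$. If $v_n = u_nr$ escapes, it follows that $\langle v_n\xi v_n^*, \xi\rangle \to 0$ for all $\xi \in L^2(N_i)$. This fails for any non-zero $\xi = rb_fr$.
\end{proof}

Property (S) and exactness enter the paper only through the following lemma.

\begin{lemma}\label{Lem=AO}
Suppose that $Q$ has no amenable direct summand. Let $J \subseteq \{1,2\}$ be non-empty and suppose that $G_i$ has property (S) for $i \in J$. Let $Y$ be such that $\Gamma$ acts on $Y' = \prod_{i \in J} G_i \times Y$ freely, with a measurable fundamental domain. Let $(\xi_n)$ be a subtracial sequence of $Q$-central vectors in $pL^2(N_Y)p$ that escapes along $G_i$ for all $i \in J$. Then $\|\xi_n\|_2 \to 0$.
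\end{lemma}
\begin{proof}
Otherwise $\xi = (\xi_n)$ is non-zero in some ultrapower of $L^2(N_Y)$. Since the sequence is subtracial, the closed span $\cH$ of $M\xi M$ is a normal $M$-$M$ bimodule. With $\eta_i$ as in \eqref{Eqn=S}, put $\eta(\gamma) = \bigotimes_{i \in J}\eta_i(\pi_i(\gamma))$ and define the isometry
\[
V: L^2(N_Y) \to L^2(N_{Y'}), \qquad V(\zeta \otimes \delta_\gamma) = \eta(\gamma) \otimes \zeta \otimes \delta_\gamma .
\]
For $a,b \in \Gamma$ we have
\[
\|V(\lambda_a \xi_n \lambda_b) - \lambda_a V(\xi_n)\lambda_b\|_2^2 = \sum_\gamma \|\eta(a\gamma b) - a \cdot \eta(\gamma)\|_2^2 \, \|(\xi_n)_\gamma\|_2^2 ,
\]
which tends to $0$ because $(\xi_n)$ escapes. The representation $L^2(Y')$ is a multiple of the regular one, so $L^2(N_{Y'})$ is a multiple of the coarse bimodule. Therefore the action of $A \otimes_{\mathrm{alg}} A^{\op}$ on $\cH$, where $A = C_r^*(\Gamma)$, is continuous for the minimal tensor norm.

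Since $A$ is exact it has property C \cite[Sections 9.2 and 9.3]{BO08}. This means that the canonical map $A^{**} \otimes_{\mathrm{alg}} B^{**} \to (A \otimes_{\min} B)^{**}$ is continuous for the minimal norm, for every C$^*$-algebra $B$. As $\cH$ is normal, the action of $M \otimes_{\mathrm{alg}} M^{\op}$ on $\cH$ is continuous for the minimal norm as well. The closure of $Q\xi$ is the standard bimodule of a non-zero direct summand of $Q$. That summand is amenable by \cite{Co76}, a contradiction.
\end{proof}

For $J = \{1\}$ we will use the lemma in the following equivalent form. If $\Xi \subseteq pL^2(N_Y)p$ is a subtracial set of $Q$-central vectors whose norms are bounded away from $0$, then there are a compact set $C \subseteq G_1$ and $\epsilon > 0$ with
\begin{equation}\label{Eqn=Uniform}
\|\Pi_C \xi\|_2 \geq \epsilon \quad \text{for all } \xi \in \Xi .
\end{equation}

\begin{proposition}\label{Prop=Bounded}
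Suppose that $Q$ has no amenable direct summand.
\begin{enumerate}
\item\label{Item=Bd1} If $G_1$ and $G_2$ have property (S) and $P$ has no amenable direct summand, then $s_1(Q) \neq 0$ or $s_2(Q) \neq 0$.
\item\label{Item=Bd2} If $G_1$ has property (S) and $Q$ is bounded along $G_2$, then $P$ is bounded along $G_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\eqref{Item=Bd1} If both projections vanish, Lemma \ref{Lem=Escape} gives unitaries in $Q$ that escape along both factors. They are $P$-central and subtracial. This contradicts Lemma \ref{Lem=AO} for $P$, with $J = \{1,2\}$ and $Y$ a point.

\eqref{Item=Bd2} Suppose $r = p - s_1(P) \neq 0$. This projection is central in $P' \cap pMp$, so it commutes with $Q$. Take $u_n \in \cU(P)$ such that $(u_nr)$ escapes along $G_1$. Take $f \in C_c(G_2)^+$ with $rb_f \neq 0$, where $b_f$ is associated with $Q$. The vectors $\xi_n = u_nrb_f \in pL^2(N_2)p$ are $Q$-central and have constant non-zero norm. They are subtracial by Lemma \ref{Lem=Average} \eqref{Item=Av2}. For $\zeta \in L^2(G_2)$, $\gamma \in \Gamma$ and compact $C \subseteq G_1$,
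\[
\|\Pi_C(u_nr(\zeta \otimes \delta_\gamma))\|_2 = \|\zeta\|_2 \, \|\Pi_{C\pi_1(\gamma)^{-1}}(u_nr)\|_2 \to 0 .
\]
By density $(\xi_n)$ escapes along $G_1$. This contradicts Lemma \ref{Lem=AO} with $J = \{1\}$ and $Y = G_2$.
\end{proof}

Finally, boundedness lets us pass from a closed subgroup to any of its open subgroups.

\begin{lemma}\label{Lem=OpenSubgroup}
Suppose that $Q$ is bounded along $G_i$. Let $\Gamma_0 < \Gamma$ and let $z \leq p$ be a $\Gamma_0$-wandering projection that commutes with $Q$. Let $H < G_i$ be a closed subgroup containing $\pi_i(\Gamma_0)$ and let $U < H$ be an open subgroup. Then $Q \prec_M \cL(\Gamma_0 \cap \pi_i^{-1}(U))$.
\end{lemma}
\begin{proof}
Put $\Lambda = \Gamma_0 \cap \pi_i^{-1}(U)$ and choose $f \geq 0$ with $zb_f(1)z \neq 0$. The operator $T = \int_U zb_f(h)z \, dh$ is non-zero, is bounded by Lemma \ref{Lem=Average} \eqref{Item=Av2}, and commutes with $Q$. For $\gamma \in \Gamma_0$,
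\[
\rho_\gamma T\rho_\gamma^* = \int_{\pi_i(\gamma)U} zb_f(h)z \, dh .
\]
So $T \in \rho(\Lambda)'$, and $\sum_{\gamma \in \Gamma_0/\Lambda}\rho_\gamma T\rho_\gamma^* \leq \int_H zb_f(h)z\,dh \leq cz$ for some $c$. Hence $\Theta_\Lambda(T) \leq c\,\Theta_{\Gamma_0}(z) \leq c$, and $T$ has finite trace.
\end{proof}

\section{Locating commuting subalgebras by projective representations}\label{Sect=Locate}

The goal of this section is Theorem \ref{Thm=Structure}. Its proof uses the following lemma twice, once for each factor.

\begin{lemma}\label{Lem=Mackey}
Let $\Lambda < \Gamma$. Let $\fB$ be a C$^*$-algebra of bounded continuous fields $b: G_i \to B(\ell^2(\Gamma))$ with $b(\pi_i(\gamma)g) = \rho_\gamma b(g)\rho_\gamma^*$ for $\gamma \in \Lambda$. Suppose that the right translations $\alpha_g$ define a point-norm continuous action on $\fB$. Let $X \subseteq pMp$ have a weakly dense C$^*$-subalgebra $X_0$ with $X_0\fB \subseteq \fB$.

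Let $\cR$ be the weak closure of $\{b(1) \mid b \in \fB\}$. Let $z$ be a minimal central projection of $\cR$ with $z\cR = B(\cH)$, and suppose that some $zb(1)$ is a non-zero compact operator on $\cH$. Then there are a closed subgroup $H < G_i$ and a projective representation $w$ of $H$ on $\cH$ such that:
\begin{enumerate}
\item\label{Item=Ma1} $w_h \, zb(1) \, w_h^* = zb(h)$ for $h \in H$ and $b \in \fB$.
\item\label{Item=Ma2} If $\gamma \in \Lambda$ and $\pi_i(\gamma) \in H$, then $\rho_\gamma$ commutes with $z$ and $\Ad\rho_\gamma = \Ad w_{\pi_i(\gamma)}$ on $z\cR$. For all other $\gamma \in \Lambda$, $\rho_\gamma z\rho_\gamma^*$ is orthogonal to $z$.
\item\label{Item=Ma3} $X$ commutes with $z$, and $Xz \subseteq w(H)' \subseteq B(\cH)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\sigma(b) = zb(1)$. This is an irreducible representation of $\fB$ on $\cH$ whose image contains a non-zero compact operator. So the image contains $K(\cH)$, as its smallest non-zero closed ideal. Let $H$ be the stabilizer of the ideal $\ker\sigma$. It is closed because $\alpha$ is continuous. Now $H$ acts continuously on $\sigma(\fB)$ and preserves $K(\cH)$. This defines $w$. Since $K(\cH)$ is an essential ideal, $\Ad w_h$ implements the action on all of $\sigma(\fB)$, which is \eqref{Item=Ma1}.

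Let $\gamma \in \Lambda$ and $g = \pi_i(\gamma)$. Then $\rho_\gamma$ normalizes $\cR$, so $z_\gamma = \rho_\gamma z\rho_\gamma^*$ is a minimal central projection. The representation $b \mapsto z_\gamma b(1)$ is a multiple of $\sigma \circ \alpha_g^{-1}$. Distinct minimal central projections carry disjoint representations. So $z_\gamma = z$ if and only if $\sigma \circ \alpha_g^{-1}$ is equivalent to $\sigma$. Equivalence forces $g \in H$, and the converse holds by \eqref{Item=Ma1}. In that case $\rho_\gamma \sigma(b)\rho_\gamma^* = zb(g)$, which proves \eqref{Item=Ma2}.

We have $X\cR \subseteq \cR$. For $x \in X$ this gives $xz = zxz$ and $x^*z = zx^*z$, so $x$ commutes with $z$ and $xz \in z\cR$. For $x \in X_0$ and $h \in H$, apply \eqref{Item=Ma1} to $xb$ and to $b$:
\[
w_h \, xz \, \sigma(b) \, w_h^* = z\,x\,b(h) = xz \, w_h \, \sigma(b) \, w_h^* .
\]
So $xz$ commutes with $w_h$, and \eqref{Item=Ma3} follows by density.
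\end{proof}

In the rest of this section $G_1$ has property (S), the algebra $Q \subseteq pMp$ has no amenable direct summand and is bounded along $G_2$, and $P = Q' \cap pMp$. We first locate $P$.

\begin{proposition}\label{Prop=FirstStep}
There is a closed subgroup $H < G_2$ with the following properties, where $\Lambda = \pi_2^{-1}(H)$. There are a $\Lambda$-wandering projection $z \leq p$ commuting with $Q$ and $P$, a factorization $z\ell^2(\Gamma) = \cH \otimes \cK$ and a projective representation $w$ of $H$ on $\cH$ such that:
\begin{enumerate}
\item\label{Item=Fi1} $Qz \subseteq 1 \otimes B(\cK)$ and $Pz \subseteq w(H)' \otimes 1$.
\item\label{Item=Fi2} $\Ad\rho_\gamma = \Ad w_{\pi_2(\gamma)}$ on $B(\cH) \otimes 1$ for $\gamma \in \Lambda$.
\item\label{Item=Fi3} There is a rank one projection $e \in B(\cH)$ for which $\int_H w_hew_h^* \, dh$ is bounded.
\end{enumerate}
\end{proposition}
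\begin{proof}
Put $B = Q' \cap pN_2p$ and fix a separable, weakly dense, unital C$^*$-subalgebra $P_0 \subseteq P$. Let $\fB \subseteq B \cap N_2^c$ be the C$^*$-algebra generated by the elements $xb_fy$ with $x,y \in P_0$ and $f \in C_c(G_2)$. It is separable and $\alpha$-invariant. By invariance, the set $\{b(g) \mid b \in \fB\}$ does not depend on $g$. Let $\cR$ be its weak closure, which commutes with $Q$.

Choose $f_0 \geq 0$ with $b_0 := b_{f_0} \neq 0$, and $\delta > 0$ such that $q := 1_{(\delta,\infty)}(b_0) \in B$ is non-zero. Since $q \leq \delta^{-1}b_0$, Lemma \ref{Lem=Average} \eqref{Item=Av2} shows that $\Tr(q) < \infty$ and that $\cU(qBq)$ is a subtracial set of $Q$-central vectors.

\vspace{0.3cm}

\noindent {\it Claim:} There is a non-zero, positive, square integrable field of Hilbert--Schmidt operators $k: G_2 \to B(\ell^2(\Gamma))$ that satisfies $k = qkq$ and commutes with $qBq$.

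\vspace{0.3cm}

\noindent {\it Proof of the claim.} By \eqref{Eqn=Uniform} with $Y = G_2$, there are a compact set $C \subseteq G_1$ and $\epsilon > 0$ with $\|\Pi_C u\|_2 \geq \epsilon$ for all $u \in \cU(qBq)$. Choose a compact set $D \subseteq G_2$ with $\|q - 1_Dq\|_2 \leq \epsilon/4$. Then $\|u - 1_Du1_D\|_2 \leq \epsilon/2$, so that $\|\Pi_C(1_Du1_D)\|_2 \geq \epsilon/2$. The Fourier coefficients of $\Pi_C(1_Du1_D)$ vanish outside the set
\[
F = \{1\} \cup \bigl(\Gamma \cap (C \times DD^{-1})\bigr),
\]
which is finite because $\Gamma$ is discrete. Let $p_F$ be the projection onto $\ell^2(F)$. We obtain
\[
\int_D \|p_F \, u(g) \, p_F\|_{\HS}^2 \, dg \geq \int_D \|p_F \, u(g)\delta_1\|^2 \, dg \geq \epsilon^2/4 .
\]
In the Hilbert space of square integrable Hilbert--Schmidt fields, put $k_0(g) = 1_D(g) \, q(g)p_Fq(g)$. The inequality says that $\langle uk_0u^*, k_0\rangle \geq \epsilon^2/4$ for all $u \in \cU(qBq)$. The element $k$ of minimal norm in the closed convex hull of the fields $uk_0u^*$ is therefore non-zero, and it has the other properties as well.

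\vspace{0.3cm}

\noindent {\it Remainder of the proof.} Since $\fB$ is separable, there is a $g \in G_2$ with the following properties. The operator $k(g)$ is non-zero, positive and compact, its support lies under $q_g := 1_{(\delta,\infty)}(b_0(g)) \in \cR$, and it commutes with $q_gb(g)q_g$ for all $b \in \fB$. An eigenspace of $k(g)$ for a non-zero eigenvalue is then a finite-dimensional subspace invariant under $q_g\cR q_g$. So $q_g\cR q_g$ has a matrix algebra as a direct summand. Let $z$ be the central support of this summand in $\cR$. Then $z$ is a minimal central projection, $z\cR = B(\cH)$ is a type I factor, and $zq_g$ has finite non-zero rank in it.

Put $b = \alpha_g((b_0 - \delta)_+) \in \fB$. Then $zb(1)$ has support $zq_g$, so it is a non-zero compact operator on $\cH$. Apply Lemma \ref{Lem=Mackey} to the group $\Gamma$ and to $X = P$. This gives $H$ and $w$, and shows that $z$ is $\Lambda$-wandering. Write $z\ell^2(\Gamma) = \cH \otimes \cK$ with $z\cR = B(\cH) \otimes 1$. Then \eqref{Item=Fi1} and \eqref{Item=Fi2} hold.

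For \eqref{Item=Fi3}, take $f \geq 0$ with $zb_f(1) \neq 0$ and a rank one projection $e$ dominated by a multiple of $zb_f(1)$. Then $w_hew_h^*$ is dominated by the same multiple of $zb_f(h)$, and we conclude by Lemma \ref{Lem=Average} \eqref{Item=Av2}.
\end{proof}

We now locate $Q$ as well. No assumption is made on the size of $P$.

\begin{theorem}\label{Thm=Structure}
Suppose that $G_1$ has property (S). Let $Q \subseteq pMp$ be bounded along $G_2$ and without amenable direct summand, and let $P = Q' \cap pMp$. Then there are closed subgroups $H_i < G_i$, projective representations $w_i$ of $H_i$ on $\cH_i$, and a projection $z_0 \leq p$ such that, with $\Gamma_0 = \Gamma \cap (H_1 \times H_2)$:
\begin{enumerate}
\item $z_0$ is $\Gamma_0$-wandering and commutes with $Q$ and $P$.
\item $z_0\ell^2(\Gamma) = \cH_1 \otimes \cH_2 \otimes \CC^m$ for some finite $m$. For $\gamma \in \Gamma_0$, conjugation by $\rho_\gamma$ acts on $B(\cH_i)$ as $\Ad w_i(\pi_i(\gamma))$.
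\item $Qz_0 \subseteq w_1(H_1)' \otimes 1 \otimes 1$ and $Pz_0 \subseteq 1 \otimes w_2(H_2)' \otimes 1$. Both commutants $w_i(H_i)'$ are finite von Neumann algebras.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $H, \Lambda, z, \cH, \cK, w, e$ from Proposition \ref{Prop=FirstStep}. Operators on $\cH \otimes \cK$ are extended by zero to $\ell^2(\Gamma)$. Put $e_h = w_hew_h^*$.

Let $Y = \Gamma \times_\Lambda H$ be the $\Gamma$-space induced from the left translation action of $\Lambda$ on $H$, with left Haar measure. Restriction to $H$ identifies $N_Y$ with the $\Lambda$-equivariant fields on $H$, and
\begin{equation}\label{Eqn=InducedTrace}
\Tr(T) = \sum_{t \in \Gamma/\Lambda} \int_H \langle T(h)\delta_t, \delta_t\rangle \, dh .
\end{equation}
Likewise $N_{G_1 \times Y}$ consists of the $\Lambda$-equivariant fields on $G_1 \times H$. Since $\Lambda$ is discrete in $G_1 \times H$, the action of $\Gamma$ on $G_1 \times Y$ is free and has a measurable fundamental domain.

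For $a \in B(\cH)$ put $\widehat{a}(h) = w_haw_h^* \otimes 1$. By parts \eqref{Item=Fi1} and \eqref{Item=Fi2} of Proposition \ref{Prop=FirstStep}, the map $a \mapsto \widehat{a}$ is a $*$-homomorphism into $Q' \cap pN_Yp$. By part \eqref{Item=Fi3} and \eqref{Eqn=InducedTrace}, there is a $c$ with
\[
\Tr(x^*\widehat{e}\,x) \leq c\,\tau(x^*\Theta_\Lambda(z)x) \leq c\|x\|_2^2, \qquad x \in M .
\]
For $t \in H$ let $\beta_t$ be right translation by $t$, and let $v_t = \widehat{a}$ with $a = ew_t^*$. Then $v_tv_t^* = \widehat{e}$ and $v_t^*v_t = \beta_t(\widehat{e})$. These two projections have the same finite non-zero trace, while $\beta_t$ scales the trace by the modular function of $H$. So $H$ is unimodular and $\beta_t$ preserves the trace. It follows that $\{v_t \mid t \in H\}$ is a subtracial set of $Q$-central vectors of constant norm. By \eqref{Eqn=Uniform} there are a compact set $C \subseteq G_1$ and $\epsilon > 0$ with
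\begin{equation}\label{Eqn=Overlap}
\|\Pi_C v_t\|_2 \geq \epsilon \quad \text{for all } t \in H .
\end{equation}

\vspace{0.3cm}

\noindent {\it Claim:} There is a non-zero bounded field $a: G_1 \to K(\cK)$ such that $\sup_g \|a(gs) - a(g)\| \to 0$ as $s \to 1$, and
\begin{equation}\label{Eqn=Equivariant}
1 \otimes a(\pi_1(\gamma)g) = \rho_\gamma(1 \otimes a(g))\rho_\gamma^*, \qquad \gamma \in \Lambda, \ g \in G_1 .
\end{equation}

\vspace{0.3cm}

\noindent {\it Proof of the claim.} Put $\mathcal{N} = \widehat{e}\,N_{G_1 \times Y}\,\widehat{e}$. Every $S \in \mathcal{N}$ has the form $S(g,h) = e_h \otimes k(g,h)$ for a bounded field $k$ of operators on $\cK$. The map $U_t(S) = v_t\beta_t(S)v_t^*$ preserves the trace and replaces $k(g,h)$ by $k(g,ht)$. So $t \mapsto U_t$ is a representation of $H$ by unitaries on $L^2(\mathcal{N})$.

Let $\varphi \in C_c(G_1)^+$ be adapted to $C$ and put $S_0 = \widehat{e}\,\varphi\,\widehat{e}$. By \eqref{Eqn=Coefficient}, $S_0 \in L^2(\mathcal{N})$. As $\beta_t$ fixes $\varphi$, we have $U_t(S_0) = v_t\varphi v_t^*$. So \eqref{Eqn=Coefficient} and \eqref{Eqn=Overlap} give
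\[
\langle U_t(S_0), S_0\rangle = \Tr(v_t\varphi v_t^*\varphi) \geq \epsilon^2 .
\]
The element $S$ of minimal norm in the closed convex hull of the $U_t(S_0)$ is thus non-zero. It is positive, bounded and $U$-invariant. By invariance and Fubini's theorem, $S(g,h) = e_h \otimes k(g)$ almost everywhere, for a field $k$ on $G_1$. Equivariance of $S$ and Proposition \ref{Prop=FirstStep} \eqref{Item=Fi2} show that $k$ satisfies \eqref{Eqn=Equivariant} almost everywhere.

Let $\mathcal{F}$ be a fundamental domain for $\Lambda$ in $G_1 \times H$. Since $\|S(\gamma y)\delta_t\| = \|S(y)\delta_{t\gamma}\|$ for $\gamma \in \Lambda$ and $y \in G_1 \times H$, unfolding the trace gives
\[
\|S\|_2^2 = \int_{\mathcal{F}} \sum_{t \in \Gamma} \|S(g,h)\delta_t\|^2 \, dg\,dh = \int_{\mathcal{F}} \|k(g)\|_{\HS}^2 \, dg\,dh .
\]
The last integrand is $\Lambda$-invariant. A compact set meets the $\Lambda$-orbits in a bounded number of points, so $g \mapsto \|k(g)\|_{\HS}^2$ is locally integrable on $G_1$. For non-zero $\psi \in C_c(G_1)^+$, the field $a(g) = \int_{G_1} k(gs)\psi(s)\,ds$ has the required properties.

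\vspace{0.3cm}

\noindent {\it Remainder of the proof.} Let $\fB$ be the C$^*$-algebra generated by the fields
\[
g \mapsto x\,(1 \otimes a(gs))\,y, \qquad x,y \in Q, \ s \in G_1 .
\]
These fields are $\Lambda$-equivariant, and right translation acts continuously on $\fB$. The values at $1$ form a non-zero C$^*$-subalgebra of $1 \otimes K(\cK)$. A C$^*$-algebra of compact operators is a direct sum of full algebras of compact operators, each acting with finite multiplicity. So its weak closure has a minimal central projection $z_0 = 1 \otimes z'$ with $z'\cK = \cH_1 \otimes \CC^m$, and Lemma \ref{Lem=Mackey} applies to the group $\Lambda$ and to $X = Q$. It gives $H_1$ and $w_1$. Put $H_2 = H$, $\cH_2 = \cH$ and $w_2 = w$.

The projection $z_0 \leq z$ commutes with $Q$ by Lemma \ref{Lem=Mackey}, and with $P$ because $Pz \subseteq B(\cH) \otimes 1$. It is $\Gamma_0$-wandering by Lemma \ref{Lem=Mackey} \eqref{Item=Ma2} and because $z$ is $\Lambda$-wandering. Statement (2) and the inclusions in (3) follow from that lemma and Proposition \ref{Prop=FirstStep}. By (2), both commutants $w_i(H_i)'$ lie in the finite algebra $z_0\rho(\Gamma_0)'z_0$.
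\end{proof}

\section{Projective representations of closed subgroups}\label{Sect=Closed}

We now determine which closed subgroups of a rank one group can carry a non-amenable algebra. We use two known results.
\begin{itemize}
\item If $H$ is locally compact and second countable and $H/H^0$ is amenable, then every unitary representation of $H$ generates an amenable von Neumann algebra \cite[Corollary 6.9]{Co76}. Passing to $\widetilde{H}$, the same holds for projective representations.
\item A finitely generated algebra of Gelfand--Kirillov dimension at most one satisfies a polynomial identity \cite{SSW85}.
\end{itemize}

\begin{lemma}\label{Lem=Growth}
Let a locally compact, second countable group $H$ act continuously and properly on a locally finite tree. Suppose that the stabilizer $K$ of a vertex $o$ has at most two orbits on each sphere around $o$. Then every projective representation $w$ of $H$ generates an amenable von Neumann algebra.
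\end{lemma}
\begin{proof}
View $w$ as a unitary representation of $\widetilde{H}$. The preimage $\widetilde{K}$ of $K$ is compact and open. For a finite set $E$ of irreducible representations of $\widetilde{K}$, let $\chi_E \in C(\widetilde{K}) \subseteq C_c(\widetilde{H})$ be the corresponding central idempotent. Put
\[
d = \dim \bigl(\chi_E * C(\widetilde{K})\bigr), \qquad \mathcal{A}_E = \chi_E * C_c(\widetilde{H}) * \chi_E .
\]
For $F \in \mathcal{A}_E$ and $h \in \widetilde{H}$, the function $(k,k') \mapsto F(khk')$ on $\widetilde{K} \times \widetilde{K}$ lies in a fixed space of dimension $d^2$. The elements that move $o$ by at most $n$ form at most $2(n+1)$ double cosets of $\widetilde{K}$.

Let $\mathcal{A} \subseteq \mathcal{A}_E$ be generated by a finite self-adjoint set containing $\chi_E$, supported on elements that move $o$ by at most $r$. The products of at most $n$ generators span a space of dimension at most $2d^2(nr+1)$. So $\mathcal{A}$ satisfies a polynomial identity, and hence a multilinear one. That identity passes to the weak closure of $w(\mathcal{A})$. This closure therefore contains no large matrix algebras and is of type I. The algebras $w(\mathcal{A})$ form a directed family. Their union is weakly dense in $w(H)''$, since $w(\chi_E) \to 1$ strongly as $E$ grows.
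\end{proof}

\begin{proposition}\label{Prop=Closed}
Let $H$ be a closed subgroup of a rank one group. Suppose that some projective representation of $H$ generates a non-amenable von Neumann algebra. Then $H$ has a compact open normal subgroup.
\end{proposition}
\begin{proof}
We use standard facts on algebraic groups over local fields, for which see \cite[Chapter I]{Ma91} and \cite{Ti79}. By restriction of scalars we may assume that $H < \bG(k)$ with $k = \RR$ or $k = \QQ_\ell$. By the result of Connes above, $H$ is non-amenable.

Let $\bL$ be the Zariski closure of $H$. A proper parabolic $k$-subgroup of $\bG$ is minimal, so its group of $k$-points is amenable. Hence $\bL$ lies in no such subgroup, and $\bL^0$ is reductive by \cite{BT71}. Since $\bL(k)$ is non-amenable and $\bG$ has rank one, $\bL^0$ is an almost direct product $\bS\bC$. Here $\bS$ is almost $k$-simple of rank one and $\bC$ is anisotropic. Both are normalized by $\bL(k)$, the group $\bC(k)$ is compact, and $\bS(k)\bC(k)$ is open and of finite index in $\bL(k)$.

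The closed subgroup $H$ is a Lie group over $k$. Its Lie algebra $\mathfrak{h}$ is invariant under $H$, hence under $\bL$. So $\mathfrak{h}$ is an ideal of $\mathfrak{s} \oplus \mathfrak{c}$, where $\mathfrak{s}$ and $\mathfrak{c}$ are the Lie algebras of $\bS(k)$ and $\bC(k)$. As $\mathfrak{s}$ is simple, $\mathfrak{h} \subseteq \mathfrak{c}$ or $\mathfrak{s} \subseteq \mathfrak{h}$. In the first case $H \cap \bC(k)$ is a compact open normal subgroup of $H$. We exclude the second case, in which $H \cap \bS(k)$ is open in $\bS(k)$.

If $k = \RR$, then $H$ contains $\bS(\RR)^0$, which is cocompact in $\bL(\RR)$. So $H/H^0$ is finite, contradicting the result of Connes.

If $k = \QQ_\ell$, then $\bL(k)$ acts properly on the Bruhat--Tits tree of $\bS$, and $\bC(k)$ acts trivially. Let $U < \bS(k)$ consist of the elements that act on the tree in the same way as some element of $H$. This subgroup is open. It is non-compact, because $H \cap \bS(k)\bC(k)$ is non-compact. By the theorem of Tits and Prasad \cite{Pr82}, every proper open subgroup of the finite index subgroup $\bS(k)^+$ is compact. So $U \supseteq \bS(k)^+$. In $\bS(k)^+$ the stabilizer of an edge is transitive on the lines through that edge. Hence a vertex stabilizer in $H$ has at most two orbits on each sphere. This contradicts Lemma \ref{Lem=Growth}.
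\end{proof}

\section{Main theorem: classifying groups with commuting non-amenable subalgebras}\label{Sect=Main}

The following theorem converts commuting subalgebras into commuting subgroups. The group $G_2$ is arbitrary, subject to the standing assumptions.

\begin{theorem}\label{Thm=MainImplication}
Suppose that $G_1$ is a rank one group. Let $Q \subseteq pMp$ be bounded along $G_2$ and without amenable direct summand, and let $P = Q' \cap pMp$. Then there is a subgroup $\Sigma < \Gamma$ such that:
\begin{enumerate}
\item $\pi_1(\Sigma)$ is relatively compact and $P \prec_M \cL(\Sigma)$.
\item Every finite subset of $\Sigma$ has a non-amenable centralizer in $\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $H_1, H_2, \Gamma_0, w_1$ and $z_0$ from Theorem \ref{Thm=Structure}. The finite algebra $w_1(H_1)'$ contains the non-amenable algebra $Qz_0$. So it is non-amenable, and so is $w_1(H_1)''$. By Proposition \ref{Prop=Closed}, $H_1$ has a compact open normal subgroup $K$. Put
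\[
\Sigma = \Gamma \cap (K \times H_2),
\]
a normal subgroup of $\Gamma_0$. By Proposition \ref{Prop=Bounded} \eqref{Item=Bd2}, $P$ is bounded along $G_1$. Lemma \ref{Lem=OpenSubgroup}, applied to $P$ and $K < H_1$, gives $P \prec_M \cL(\Sigma)$.

Since $K$ is compact and $\Gamma$ is discrete, $\pi_2|_\Sigma$ has finite kernel and discrete image. The closure $H$ of $\pi_2(\Gamma_0)$ normalizes the discrete group $\pi_2(\Sigma)$. So for a finite set $F \subseteq \Sigma$, the centralizer $U$ of $\pi_2(F)$ in $H$ is open in $H$. Put $\Lambda = \Gamma_0 \cap \pi_2^{-1}(U)$. Lemma \ref{Lem=OpenSubgroup}, now applied to $Q$, gives $Q \prec_M \cL(\Lambda)$. Hence $\Lambda$ is non-amenable.

The $\Lambda$-conjugates of an element of $F$ lie in a single fibre of $\pi_2|_\Sigma$, so they are finite in number. Therefore the centralizer of $F$ in $\Lambda$ has finite index in $\Lambda$, and it is non-amenable.
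\end{proof}

We collect the consequences. The next theorem contains Theorem \ref{Thm=A} and the first part of Theorem \ref{Thm=C}.

\begin{theorem}\label{Thm=Dichotomy}
Let $G_1, G_2$ be rank one groups and let $\Gamma < G_1 \times G_2$ be discrete. The following are equivalent:
\begin{enumerate}
\item\label{Item=D1} Some $Q \subseteq pMp$ without amenable direct summand has a non-amenable relative commutant in $pMp$.
\item\label{Item=D2} $\cL(\FF_2 \times \FF_2)$ embeds into a corner of $M$.
\item\label{Item=D3} $\Gamma$ contains $\FF_2 \times \FF_2$.
\end{enumerate}
Moreover, suppose that some $Q \subseteq pMp$ without amenable direct summand is bounded along $G_1$ or $G_2$ and has a relative commutant that is not atomic. Then $\Gamma$ contains $\ZZ \times \FF_2$.
\end{theorem}
\begin{proof}
It is clear that \eqref{Item=D3} implies \eqref{Item=D2} and that \eqref{Item=D2} implies \eqref{Item=D1}. For the rest, note that every non-amenable subgroup of $\Gamma$ contains $\FF_2$. Indeed, one of its two projections is a non-amenable linear group in characteristic zero. That projection contains $\FF_2$ by \cite{Ti72}, and free groups lift.

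Assume \eqref{Item=D1} and put $P = Q' \cap pMp$. After cutting by a central projection of $P$, we may assume that $P$ has no amenable direct summand. By Proposition \ref{Prop=Bounded} \eqref{Item=Bd1}, and after interchanging the factors if necessary, $s_2(Q) \neq 0$. Cutting by this central projection of $P$, we may assume that $Q$ is bounded along $G_2$. Take $\Sigma$ from Theorem \ref{Thm=MainImplication}. It is non-amenable, so it contains a copy of $\FF_2$. The centralizer of this copy is non-amenable and contains a second copy of $\FF_2$. The two copies intersect trivially, since $\FF_2$ has trivial center. This proves \eqref{Item=D3}.

For the last statement we may assume that $Q$ is bounded along $G_2$ and that $P$ is diffuse. Then $\Sigma$ is infinite, so $\pi_2(\Sigma)$ is an infinite discrete subgroup of $G_2$. Such a group has an element of infinite order. Indeed, by the Jordan--Schur theorem a torsion subgroup of $G_2$ has an abelian subgroup of finite index. That subgroup is diagonalizable over a finite field extension, with roots of unity as eigenvalues, so it is relatively compact. Hence $\Sigma$ contains a copy of $\ZZ$ whose centralizer contains $\FF_2$, and $\Gamma$ contains $\ZZ \times \FF_2$.
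\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor=B}]
The group $\Gamma$ is icc and embeds into $\PGL_2(\CC)$, where non-trivial elements have virtually abelian centralizers. So $\Gamma$ does not contain $\FF_2 \times \FF_2$. Suppose that an amplification of $M$ contains $Q_1 \mathbin{\overline{\otimes}} Q_2$ with $Q_1, Q_2$ non-amenable $\mathrm{II}_1$ factors. Cutting by a small projection of $Q_1$ places such a pair in a corner of $M$, contradicting Theorem \ref{Thm=A}. Consequently, if a subfactor of $M$ is a tensor product of two $\mathrm{II}_1$ factors, then one of them is amenable. It is then hyperfinite \cite{Co76}, so the subfactor is not full.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{Thm=C}]
Let $\mathbb{A}_f$ be the ring of finite adeles. The group $\Gamma = \PGL_2(\QQ)$ is exact and is discrete in $\PGL_2(\RR) \times \PGL_2(\mathbb{A}_f)$. Its subgroup $\PGL_2(\ZZ)$ is relatively compact in the second factor. So every $Q \subseteq \cL(\PGL_2(\ZZ))$ is bounded along that factor. Suppose that $Q$ has no amenable direct summand and that its relative commutant has a diffuse direct summand. Cut by this summand and apply Theorem \ref{Thm=MainImplication}. Then $\Sigma$ is infinite, so some non-trivial element of $\PGL_2(\QQ)$ has a non-amenable centralizer. This is impossible.
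\end{proof}

\begin{remark}
Commuting subalgebras of $\cL(\Gamma)$ do arise from non-discrete groups. Let $\Gamma$ be a lattice and let $p_i \in \cL(G_i)$ be projections of finite Plancherel trace. The range of $p_1 \otimes p_2$ in $L^2(G_1 \times G_2)$ has finite dimension over $\Gamma$ acting on the right, see \cite[Section 3.3]{GHJ89}. So $p_1\cL(G_1)p_1 \mathbin{\overline{\otimes}} p_2\cL(G_2)p_2$ embeds into an amplification of $\cL(\Gamma)$. This is why Theorem \ref{Thm=Structure} involves representations of closed subgroups, and why Theorem \ref{Thm=A} needs Proposition \ref{Prop=Closed}. Theorem \ref{Thm=Structure} itself also applies when $G_1$ and $G_2$ are automorphism groups of locally finite regular trees.
\end{remark}

\begin{remark}\label{Rmk=Open}
Let $\Gamma$ be as in Theorem \ref{Thm=C}. If $\cL(\Gamma)$ is not solid, then some $Q$ without amenable direct summand has a diffuse relative commutant. By our results this commutant is amenable and $s_1(Q) = s_2(Q) = 0$. We do not know how to exclude such a $Q$.

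Such algebras do exist for $\FF_2 \times \FF_2$, viewed as a discrete subgroup of $\PGL_2(\RR) \times \PGL_2(\RR)$. Take commuting hyperfinite $\mathrm{II}_1$ subfactors $R_1, R_2 \subseteq \cL(\FF_2)$ and a homomorphism $u: \FF_2 \to \cU(R_1)$ whose image generates $R_1$. The unitaries $\lambda_\gamma \otimes u_\gamma$ generate a copy $Q$ of $\cL(\FF_2)$ that commutes with $1 \otimes R_2$. Since $R_1$ is diffuse, some sequence $u_{\gamma_n}$ tends weakly to $0$. Then $\lambda_{\gamma_n} \otimes u_{\gamma_n}$ escapes along both factors, so $s_1(Q) = s_2(Q) = 0$ by Lemma \ref{Lem=Escape}. A proof of solidity must therefore treat subalgebras that Theorem \ref{Thm=Structure} does not reach.
\end{remark}

\end{document}
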